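\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\om}{\overline{m}}

\begin{document}

\title{Power-Law Metastability and Zero-Noise Limits for Flows with Intermingled Basins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small non-degenerate random perturbations of a deterministic flow with a finite collection of invariant surfaces. The motion on each surface is chaotic, and the basins of the surfaces are intermingled, as in Kan's example. The quasi-potential between the attracting surfaces is then zero, and the Freidlin--Wentzell theory does not tell which of them is selected by the noise. We prove that the time needed to pass from the $k$-th attracting surface to another one is asymptotically exponential with mean $\eps^{-\gamma_k+o(1)}$. The number $\gamma_k$ is given by a variational formula in terms of entropies and Lyapunov exponents of the unperturbed flow. The surfaces may have any codimension, and the normal linearization need not be irreducible or conformal. If one exponent exceeds all the others, the invariant measures converge to the SRB measure of the corresponding surface, whatever the noise.

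For the associated parabolic equation, we obtain an approximation of the solution by a finite Markov chain. It is uniform over all times larger than an arbitrarily small power of $1/\eps$, including the critical time scales.
\end{abstract}

\section{Introduction} \label{intro}

Consider the dynamical system
\[
\dot{X}_t = v(X_t)
\]
on a closed connected Riemannian manifold $M$ of dimension $d$, and let $\phi_t$ be its flow. All manifolds and vector fields are infinitely smooth. Let $\cM_1,\dots,\cM_m$ be disjoint closed connected submanifolds of dimension less than $d$ (surfaces, for short) that are invariant under the flow. We assume that:

(a) There are a continuous invariant splitting $TM = E^u \oplus E^{cs}$ and $c>0$ such that $|D\phi_t \xi| \geq c e^{ct} \max(1, |D\phi_t \xi'|)$ for $t \geq 0$, $x \in M$, and unit vectors $\xi \in E^u(x)$, $\xi' \in E^{cs}(x)$.

(b) The restriction of $\phi_t$ to each $\cM_k$ is a topologically mixing Anosov flow whose unstable bundle is $E^u$.

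Thus the flow is partially hyperbolic. The bundle $E^u$ is tangent to a unique foliation, and each of its leaves (the unstable leaves) either lies in one of the surfaces or meets none of them.

For $x \in \cM_k$, let $A_t(x)$ be the map induced by $D\phi_t(x)$ on the normal bundle $TM/T\cM_k$, and let $J_t(x)$ be the Jacobian of $D\phi_t(x)$ on $E^u$. For an invariant probability measure $\mu$ on $\cM_k$ with entropy $h(\mu)$, put
\[
\lambda(\mu) = \lim_{t \to \infty} \frac{1}{t} \int \ln \|A_t\| \, d\mu, \qquad \chi(\mu) = \int \ln J_1 \, d\mu, \qquad I(\mu) = \chi(\mu) - h(\mu).
\]
It is known \cite{BR} that $I(\mu) \geq 0$, with equality for exactly one measure, the Sinai--Ruelle--Bowen (SRB) measure $\pi_k$. We call $\cM_k$ attracting if $\lambda(\pi_k)<0$ and repelling if $\lambda(\pi_k)>0$. The basin
\[
\mathcal{B}_k = \{x: \lim_{t \to \infty} \dist(\phi_t x, \cM_k) = 0\}
\]
of an attracting surface has positive volume (see Section~\ref{core}). We are interested in the situation where the attraction holds only on average and the basins are intermingled:

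(c) $\lambda(\pi_k) \neq 0$ for each $k$, at least one surface is attracting, and each surface carries an ergodic measure with $\lambda(\mu)>0$.

(d) If $O$ is a non-empty open subset of an unstable leaf that does not meet the surfaces, then $\inf_{t \geq 0} \dist(\phi_t O, \cM_k) = 0$ for each attracting $\cM_k$.

Examples with any number of surfaces are given in Section~\ref{exam}. With each surface we associate the number
\begin{equation} \label{gam}
\gamma_k = \inf \Big\{ \frac{I(\mu)}{\lambda(\mu)}: ~\mu \text{ is an ergodic measure on } \cM_k, ~\lambda(\mu)>0 \Big\}.
\end{equation}
It is positive for attracting surfaces (Lemma~\ref{press}) and zero for repelling ones. We label the surfaces so that $\gamma_1 \geq \dots \geq \gamma_m$, put $\gamma_{m+1}=0$, and let $\om$ be the number of attracting surfaces.

Next, we add a small noise:
\[
dX^\eps_t = (v + \eps^2 \tilde{v}_0)(X^\eps_t) dt + \eps \sum_{i=1}^{d'} \tilde{v}_i(X^\eps_t) \circ dW^i_t .
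\]
Here $W^i$ are independent Wiener processes, and we assume that:

(e) $\mathrm{span}(\tilde{v}_1(x),\dots,\tilde{v}_{d'}(x)) = T_xM$ for each $x \in M$.

The generator of $X^\eps_t$ is $L^\eps = L + \eps^2 \tilde{L}$, where $L$ is differentiation along $v$ and $\tilde{L}$ is elliptic. The process has a unique invariant measure $\mu^\eps$. Each of $\pi_1,\dots,\pi_{\om}$ describes the statistics of a set of unperturbed trajectories of positive volume. We want to know which of them is observed, at a given time scale, in the presence of noise. For the largest time scale, this is the problem of finding the zero-noise limit of $\mu^\eps$, which goes back to Kolmogorov (see \cite{Kif}).

The Freidlin--Wentzell theory \cite{FW} does not answer these questions. By (d), there are trajectories that start arbitrarily close to one surface and come arbitrarily close to any attracting one, so the quasi-potential between attracting surfaces vanishes. The transitions take polynomial time, and formula (\ref{gam}) has the following meaning. A trajectory imitates the statistics of $\mu$ for time $t$ with probability about $e^{-I(\mu)t}$. To stretch a normal displacement from $\eps$ to order one, it needs $t = |\ln \eps|/\lambda(\mu)$. Such an event has probability about $\eps^{I(\mu)/\lambda(\mu)}$.

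We state the main result in terms of the Cauchy problem
\begin{equation} \label{cauchy}
\frac{\partial u^\eps}{\partial t} = L^\eps u^\eps, \quad t>0, \qquad u^\eps(0,\cdot) = g \in C(M).
\end{equation}

\begin{theorem} \label{main}
Under assumptions (a)--(e), there are functions $p^\eps_k \geq 0$ on $M$, $1 \leq k \leq \om$, with $\sum_k p^\eps_k = 1$, and Markov chains on $\{1,\dots,\om\}$ with generators $Q^\eps = (q_{kj}(\eps))$, such that the following hold as $\eps \downarrow 0$.

(i) $q_{kj}(\eps) = \eps^{\gamma_k + o(1)}$ for $j \neq k$, and the ratios $q_{kj}/q_{kj'}$, $j,j' \neq k$, stay bounded.

(ii) $p^\eps_k \to 1$ in measure on $\mathcal{B}_k$.

(iii) For each $\eta>0$ and each $g \in C(M)$,
\[
\sup_{x \in M} ~\sup_{t \geq \eps^{-\eta}} \Big| u^\eps(t,x) - \sum_{k,j=1}^{\om} p^\eps_k(x) \big(e^{tQ^\eps}\big)_{kj} \int g \, d\pi_j \Big| \to 0.
\]
\end{theorem}

The hierarchy of metastable distributions and the zero-noise limit can be read off from the chain.

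\begin{theorem} \label{select}
Assume (a)--(e).

(i) For $1 \leq l \leq \om$, there are weights $p^{\eps,l}_k(x) \geq 0$, $k \leq l$, with sum one, such that $p^{\eps,l}_k \to 1$ in measure on $\mathcal{B}_k$ and, uniformly in $x$,
\[
u^\eps(\eps^{-\theta},x) = \sum_{k=1}^l p^{\eps,l}_k(x) \int g \, d\pi_k + o(1) \qquad \text{if}~~ \gamma_{l+1}<\theta<\gamma_l.
\]

(ii) Each limit point of $\mu^\eps$ is a convex combination of those $\pi_k$ for which $\gamma_k = \gamma_1$.

(iii) If $\gamma_1>\gamma_2$, then $\mu^\eps \to \pi_1$ weakly. Moreover, for each $\theta>\gamma_2$, $u^\eps(t,x) \to \int g \, d\pi_1$ uniformly in $x \in M$ and $t \geq \eps^{-\theta}$.
\end{theorem}

The exponents do not depend on $\tilde{L}$. Thus, if $\gamma_1>\gamma_2$, every non-degenerate white noise selects the same measure, and the other SRB measures disappear in the limit although their basins have positive volume. The selected surface need not be the most strongly attracting one. If $A_t(x)$ is multiplication by $\exp(\int_0^t \psi(\phi_s x) ds)$, then replacing $\psi$ by $2\psi$ doubles the negative exponent $\lambda(\pi_k)$ and divides $\gamma_k$ by two.

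The rates are determined here only up to factors $\eps^{o(1)}$. In particular, we do not claim that the weights converge when $1<l<\om$, or that $\mu^\eps$ converges when $\gamma_1=\gamma_2$.

Let us discuss the earlier work. Power-law metastability near invariant surfaces was established by Freidlin and Koralov \cite{FK1}, \cite{FK2}, as a part of the program of describing long-time effects of perturbations by a motion on the simplex of invariant measures \cite{Fr}. Separating repelling hypersurfaces were treated by Koralov and Liu \cite{KL}. In those papers the unperturbed system is itself a diffusion, elliptic on the surfaces, off the surfaces, and in the angular variables around them. The exponent is a zero of the principal eigenvalue of an elliptic operator, as in the work of Baxendale and Stroock \cite{BS}. That approach gives the time scales up to constant factors, but it is not available when $L$ is of the first order, and neither setting contains the other. Polynomial transition times also arise in planar heteroclinic networks \cite{BCP}.

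Riddled and intermingled basins were discovered in \cite{AYYK} and \cite{Kan}. Power laws for the lifetime of such attractors under noise were derived in the physics literature, from model problems valid near bifurcations \cite{OAKSY}, \cite{VHO}. For skew products with one-dimensional fibers and no noise, Keller \cite{Kel} expressed the local scaling of the basins through a zero of a pressure function, which is a scalar counterpart of (\ref{gam}). Dolgopyat, Viana and Yang \cite{DVY} constructed systems with any number of intermingled basins, and showed that different deterministic perturbations can select any combination of their physical measures. For Markov chain limits in metastable expanding maps, see \cite{DW}. We know of no earlier proof of the lifetime asymptotics, or of a selection rule under noise, for systems with intermingled basins.

We use unstable discs in the manner of Dolgopyat \cite{Dol}. The branching construction in Section~\ref{pairs} adapts Katok's horseshoes \cite{Kat}, with cones for a matrix cocycle as in \cite{Kal} and \cite{CPZ}. We apply it to pairs of discs driven by the same noise. With a measure that expands the normal direction, the two discs separate, so one of them must leave the surface. With the SRB measure they merge, which gives the loss of memory. This replaces the martingale and Harnack-type estimates of the elliptic theory.

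The paper is organized as follows. Section~\ref{discs} represents the distribution of the process by unstable discs. In Section~\ref{near}, we bound from below the time spent near an attracting surface. The matching upper bound and the loss of memory are proved in Section~\ref{pairs}. Section~\ref{meta} contains the exponential law (Theorem~\ref{expo}), the proofs of Theorems~\ref{main} and~\ref{select}, and examples.

\section{The perturbed process and unstable discs} \label{discs}

We write $\ell = |\ln \eps|$. The positive constants $C$ and $c$ do not depend on $\eps$ and may change from line to line. The parameter $\eps$ is always taken small after all other quantities are fixed. Nearby points and vectors are compared in local coordinates. The hitting time of a closed set $K$ by $X^\eps_t$ is $\tau(K)$. Standard facts on Anosov flows can be found in \cite{FH}.

\subsection{Admissible realizations of the noise}

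Let $F_{s,t}$ be the stochastic flow of diffeomorphisms of our equation, and $F_t = F_{0,t}$. Treat $\eps$ as an additional space variable. By \cite[Ch.~4]{Kun}, on a bounded time interval $F_{s,t}(x)$ is smooth in $(x,\eps)$, and the suprema of its derivatives have moments of all orders. Hence there is $\eps_1 = \eps^{1-o(1)} \geq \eps$ such that
\[
\dist_{C^2}(F_{s,t}, \phi_{t-s}) \leq \eps_1 \qquad \text{for}~~ 0 \leq s \leq t \leq \min(s+2, \eps^{-\gamma_1-2}),
\]
outside an event whose probability is smaller than any power of $\eps$. Such realizations are called \emph{admissible}. Statements about them refer to times below $\eps^{-\gamma_1-2}$ and hold for any starting time. The flow $\phi_t$ itself is admissible with $\eps=\eps_1=0$.

A linear change of time does not affect (\ref{gam}). We may therefore assume that the factor $ce^{ct}$ in (a) is as large as we wish for $t \geq 1$. Put
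\[
\mathsf{e}(x) = \tfrac{1}{2}\min\{|D\phi_1 \xi|: \xi \in E^u(x),~|\xi|=1\}, \qquad \beta = \frac{\ln 2}{4 \ln \max \mathsf{e}}.
\]
We may assume that $\mathsf{e} \geq 4$, and that $\|A_1(x)\| \leq \mathsf{e}(x)/4$ on the surfaces.

The bundles $E^u$ and $E^{cs}$ are H\"older continuous with some exponent $\vartheta \in (0,1)$. A submanifold of dimension $\dim E^u$ is \emph{nearly unstable} if its tangent planes make an angle at most $\eps^{\vartheta/2}$ with $E^u$ and its second fundamental form is bounded by a large constant $C_0$. Fix a small $\rho>0$. A \emph{disc} of radius $r \leq \rho$ is an intrinsic ball $D$ of radius $r$ in a nearly unstable submanifold that also contains the concentric ball $\hat{D}$ of radius $2r$. The disc is \emph{full} if $r=\rho$. Its normalized volume is denoted by $\nu_D$.

The usual cone and distortion estimates (see \cite{Dol}) use only (a) and the $C^2$-closeness of the maps to the flow. For admissible $F$ and $t \geq 1$ they give:

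(P1) $F_t$ takes nearly unstable submanifolds to nearly unstable ones and multiplies the lengths of curves in them by at least $2^t$. Within distance $2\rho$ of a point $y$, the map $F_1$ multiplies these lengths by at least $\mathsf{e}(y)$.

(P2) The logarithm of the density of $(F_t)_*\nu_D$ with respect to the volume on $F_tD$ is Lipschitz in the intrinsic metric, with a constant independent of $t$.

(P3) Discs of a fixed radius form a precompact family, and their limits as $\eps \downarrow 0$ are pieces of unstable leaves. In particular, a disc that has one point close to a surface is close to it everywhere.

\begin{lemma} \label{cover}
Let $D$ be a disc, $t \geq 1$, $r \leq \rho$, and let $F$ be admissible. Let $S \subset D$ be such that $F_t\hat{D}$ contains the ball of radius $2r$ about each point of $F_tS$; this is automatic if the radius of $D$ is at least $r$. Let $D_i$ be the discs of radius $r$ centered at a maximal $r$-separated subset of $F_tS$, in the intrinsic metric. Then they cover $F_tS$ with multiplicity at most $C$, and
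\[
\big((F_t)_*\nu_D\big)\big|_{D_i} \leq w_i \nu_{D_i}, \qquad w_i = C \frac{\vol(F_t^{-1}D_i)}{\vol(D)}, \qquad \sum_i w_i \leq C,
\]
where $C$ does not depend on $t$ or $r$.
\end{lemma}
\proof The concentric balls of radius $r/2$ are disjoint, which bounds the multiplicity. The first inequality is (P2). The second holds since the sets $F_t^{-1}D_i$ lie in $\hat{D}$. \qed

\subsection{Distribution of the process starting at a point}

We say that a measure \emph{contains} another one if their difference is non-negative.

\begin{lemma} \label{small}
(i) If $|f| \leq 1$, the function $x \mapsto \EE_x f(X^\eps_1)$ is Lipschitz with constant $C/\eps$.

(ii) For each $x$, the distribution of $X^\eps_1$ contains a mixture, of mass at least $1-\eps^{\beta/2}$, of measures $\nu_D$, where the discs $D$ have radius $\eps^{1+\beta}$ and lie within $2\eps_1$ of $\phi_1 x$.
\end{lemma}
\proof Take normal coordinates that move along an unperturbed trajectory, and magnify them by $1/\eps$. On the unit ball, the backward and forward equations become uniformly parabolic, with coefficients bounded together with their derivatives. Interior estimates give (i), and show that the density $p$ of $X^\eps_1$ is Lipschitz with constant $C\eps^{-d-1}$.

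Put $r=\eps^{1+\beta}$. In normal coordinates at $\phi_1x$, restrict $(p - 2Cr\eps^{-d-1})_+$ to the ball of radius $\eps_1$, and convolve it with the uniform distribution on the ball of radius $(1+\eps_1)r$ in $E^u(\phi_1x)$. Up to a factor $1+O(\eps_1)$, the result is bounded by $p$, and each translate of this uniform distribution contains a measure $\nu_D$. The total loss of mass is $O(r\eps^{-d-1}\eps_1^d+\eps_1) \leq \eps^{\beta/2}$. \qed
\medskip

A \emph{standard measure} is a probability measure on $\hat{D}$, where $D$ is a full disc, whose density is $C$-Lipschitz, vanishes on $\partial\hat{D}$, and is at least $1/C$ on $D$.

\begin{lemma} \label{stand}
For a suitable $C$ and each $x$, the distribution of $X^\eps_{\ell^2}$ contains a mixture of standard measures of mass at least $1-2\eps^{\beta/2}$.
\end{lemma}
\proof Take a disc $D$ from Lemma~\ref{small} and an admissible $F=F_{1,\ell^2}$. Let $\varrho$ be the density of $F_*\nu_D$. On $F\hat{D}$, put $k(y,y') = (2\rho - \dist(y,y'))_+$, using the intrinsic distance, and $\bar{k}(y) = \int k(y,y')dy'$. Then
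\[
\varrho(y) = \int \frac{k(y,y')\varrho(y)}{\bar{k}(y)} dy'.
\]
If the ball of radius $2\rho$ about $y'$ lies in $FD$, the integrand is a multiple of the density of a standard measure, by (P2). By (P1), the other terms come from the $C2^{-\ell^2}$-neighborhood of $\partial D$, and their mass is smaller than any power of $\eps$. \qed

\begin{lemma} \label{equi}
Let $\nu$ be a weak limit, as $\eps \downarrow 0$, of the distributions of $X^\eps_{t(\eps)}$, where $t(\eps) \geq 2\ell^2$ and the initial points are arbitrary. Then $\nu|_{\cM_k} = \nu(\cM_k)\pi_k$ for each $k$.
\end{lemma}
\proof We first note that $(\phi_T)_*\sigma \to \pi_k$ as $T \to \infty$, uniformly over standard measures $\sigma$ on unstable leaves in $\cM_k$. Indeed, the weak stable holonomy between $C^1$-close transversals has Jacobian close to one and matches points whose forward trajectories stay close. Hence $\int g \circ \phi_T \, d\sigma$ is continuous in $\sigma$ uniformly in $T \geq 0$. The average of small translates of $\sigma$ is absolutely continuous on $\cM_k$, and the images of such a measure converge to $\pi_k$ by \cite[Theorem 5.3]{BR}. Compactness gives the uniformity.

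For each $T$, we have $\nu = (\phi_T)_*\nu_T$, where $\nu_T$ is a limit point of the distributions at time $t(\eps)-T$. By the Markov property, Lemma~\ref{stand} and (P3), $\nu_T$ is a mixture of standard measures on unstable leaves. Each of them is carried either by $\cM_k$ or by its complement. It remains to let $T \to \infty$. \qed

\section{Behavior of the process near an attracting surface} \label{near}

When one surface is considered, we drop the index $k$. We write $z(x) = \dist(x,\cM)$ and $U_\delta = \{z \leq \delta\}$, and denote by $\bar{x}$ the point of $\cM$ nearest to $x$. Fix $\delta_*>0$ such that the sets $U^k_{2\delta_*}$ are disjoint tubular neighborhoods. A subset of $\cM$ is $(T,r)$-separated if it is $r$-separated in the metric $\max_{0 \leq t \leq T} \dist(\phi_tx,\phi_ty)$.

\subsection{Moments of the distance to the surface}

\begin{lemma} \label{press}
Let $\cM$ be attracting. Then $\gamma>0$. For $0<\alpha<\gamma$ and $r>0$, there is $c>0$ such that, for all large integers $T$ and all $(T,r)$-separated sets $Y \subset \cM$,
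\[
\sum_{y \in Y} \|A_T(y)\|^\alpha J_T(y)^{-1} \leq e^{-cT}.
\]
\end{lemma}
\proof The functionals $\lambda$ and $-I$ are affine and upper semicontinuous. If $\gamma=0$, there are measures $\mu_n$ with $\lambda(\mu_n)>0$ and $I(\mu_n) \to 0$. Then $\mu_n \to \pi$ and $\lambda(\pi) \geq 0$, a contradiction.

The sequence $\alpha \ln\|A_n\| - \ln J_n$ is subadditive over $\phi_1$. By the variational principle for subadditive potentials \cite{CFH}, the upper exponential growth rate of the above sums is at most
\[
\mathcal{P}(\alpha) = \sup_\mu \big(\alpha\lambda(\mu) - I(\mu)\big).
\]
(Averaging a $\phi_1$-invariant measure along the flow does not change this functional.) The supremum is attained at an ergodic $\mu$. If $\lambda(\mu)>0$, then $\mathcal{P}(\alpha) \leq (\alpha-\gamma)\lambda(\mu)<0$. If $\lambda(\mu) \leq 0$, then $\mathcal{P}(\alpha)<0$ because $I(\mu)$ and $\lambda(\mu)$ cannot both vanish. \qed

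\begin{lemma} \label{moment}
Let $\cM$ be attracting, $0<\alpha<\gamma$, and let $\delta$ be sufficiently small. For a full disc $D$, an admissible $F$ and $r>0$, let $S_t$ be the set of $x \in D \cap U_r$ such that $F_sx \in U_\delta$ for $s \leq t$. Then
\begin{equation} \label{mom1}
\int_{S_t} z(F_tx)^\alpha d\nu_D \leq C(e^{-ct}r^\alpha + \eps_1^\alpha),
\end{equation}
\begin{equation} \label{mom2}
\nu_D\big((D \cap U_r) \setminus S_t\big) \leq C\big(r^\alpha + (t+1)\eps_1^\alpha\big),
\end{equation}
where the constants do not depend on $D$, $F$, $r$, or $t$.
\end{lemma}
\proof Take a large integer $T$, and then a small $\delta$. Put $\Phi(x) = 2\|A_T(\bar{x})\|$ on $U_\delta$ and $\Phi=0$ elsewhere. By Taylor's formula,
\begin{equation} \label{step}
z(F_Tx) \leq \Phi(x)z(x) + C_T\eps_1, \qquad x \in U_\delta.
\end{equation}
Write $x_j = F_{jT}x$. We claim that
\begin{equation} \label{prod}
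\int \prod_{j=0}^{n-1} \Phi(x_j)^\alpha \, d\nu_D \leq 2^{-n}.
\end{equation}

Apply Lemma~\ref{cover} with $t=T$, radius $\rho$ and $S = D \cap U_\delta$. Choose the centers $F_Ty_i$ successively, so that $y_i$ maximizes $\Phi$ among the points of $S$ whose images are not in the interiors of the previous discs. Then (\ref{prod}) follows by induction, once we show that $\sum_i w_i\Phi(y_i)^\alpha \leq 1/2$.

By (P2), for small $\delta$ and $\eps$ we have $w_i \leq C/J_T(\bar{y}_i)$, with $C$ independent of $T$. The points $\bar{y}_i$ are $(T,\rho')$-separated for some $\rho'>0$ independent of $T$. Indeed, otherwise the perturbed trajectories of two of the points $y_i$ stay within $2\rho'$ of each other. On a ball of radius $\rho$ in a nearly unstable submanifold, the intrinsic distance is at most twice the distance in $M$. By induction on the integer times, the intrinsic distance between the two points stays below $4\rho'$. For small $\rho'$ this contradicts the $\rho$-separation at time $T$. Lemma~\ref{press} now gives $\sum_i w_i \Phi(y_i)^\alpha \leq Ce^{-cT} \leq 1/2$.

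Iterating (\ref{step}), we obtain, on $S_{nT}$,
\[
z(x_n) \leq r\prod_{j=0}^{n-1}\Phi(x_j) + C_T\eps_1 \sum_{k=1}^n \prod_{j=k}^{n-1}\Phi(x_j).
\]
By Lemma~\ref{cover} at time $kT$ and (\ref{prod}), the integral of the $\alpha$-th power of the $k$-th product is at most $C2^{-(n-k)}$. Summing (by Minkowski's inequality if $\alpha>1$) gives (\ref{mom1}) for $t=nT$, and hence for all $t$.

For (\ref{mom2}) we may assume that $r \leq \delta$. A trajectory that first leaves $U_\delta$ between the times $nT$ and $(n+1)T$ has $z(x_n) \geq \delta/C$. We apply Chebyshev's inequality to (\ref{mom1}) and sum over $n$. \qed

\subsection{Time spent near the surface and transitions from afar} \label{core}

The \emph{core} of an attracting surface $\cM_k$ is the set
\[
V_k = \{x: \dist(x,\cM_k) \leq \eps^{1-\beta}\}.
\]
Lemma~\ref{moment} shows that there is $r_*>0$ with the following property:

(P4) If a full disc lies in $U^k_{r_*}$ and $F$ is admissible, then at least half of its points stay in $U^k_{\delta_*}$ up to time $\ell^2$ and are in $V_k$ at time $\ell^2/2$.

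For $\eps=0$ the same lemma shows that half of the points converge to $\cM_k$. Since the unstable foliation is absolutely continuous, $\vol(\mathcal{B}_k)>0$.

\begin{lemma} \label{stay}
Let $\cM$ be attracting, $0<\theta<\gamma$ and $\delta>0$. There is $c>0$ such that, for $x \in V$ and $\ell^2 \leq t \leq \eps^{-\theta}$,
\[
\PP_x\big(X^\eps_s \notin U_\delta \text{ for some } s \leq \eps^{-\theta}\big) \leq \eps^c, \qquad \PP_x(X^\eps_t \notin V) \leq \eps^c.
\]
\end{lemma}
\proof By Lemma~\ref{small}, it suffices to start from $\nu_D$, where $D$ has radius $\eps^{1+\beta}$ and $z \leq C\eps^{1-\beta}$ on $D$. Fix an admissible $F$. For $y \in D$, put $y_j=F_jy$, and let $n(y)$ be the first $n$ for which $\eps^{1+\beta}\prod_{j<n}\mathsf{e}(y_j) \geq 2\rho$. By (P1), at time $n=n(y)$ the image of $\hat{D}$ contains the ball of radius $2\rho$ about $y_n$. Moreover, $n \leq C\ell$, and $2^{-n} \leq \eps^{4\beta}$ by the choice of $\beta$.

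Near $\cM$ we have $z(y_{j+1}) \leq \frac{1}{2}\mathsf{e}(y_j)z(y_j)+\eps_1$. Therefore, for $j \leq n$,
\[
z(y_j) \leq (C\eps^{1-\beta} + n\eps_1) \, 2^{-n}\prod_{i<n}\mathsf{e}(y_i) \leq C\eps^{2\beta} \leq \eps^\beta.
\]
For each value of $n$, apply Lemma~\ref{cover} to the set $\{y: n(y)=n\}$. Then apply Lemma~\ref{moment} to the resulting full discs, with $r=\eps^\beta$ and $\alpha \in (\theta,\gamma)$, decreasing $\delta$ if necessary. By (\ref{mom2}), and by (\ref{mom1}) with Chebyshev's inequality, the two exceptional sets have measure at most
\[
C\ell\big(\eps^{\alpha\beta} + \eps^{-\theta}\eps_1^\alpha + (\eps_1/\eps^{1-\beta})^\alpha\big) \leq \eps^c. \qed
\]

The next lemma is the only place where assumption (d) is used.

\begin{lemma} \label{transit}
For each $\delta \in (0,\rho]$, there are $t_1,c>0$ with the following property. Let $D$ be a disc of radius $\delta$ at distance at least $\delta$ from all the surfaces, let $k \leq \om$, and let $F$ be admissible. Then, on a set of $\nu_D$-measure at least $c$, the trajectories are in $U^k_{\delta_*}$ at time $t_1$ and reach $V_k$ before time $\ell^2$ and before any other core.
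\end{lemma}
\proof Otherwise there are counterexamples $D_n$, with $\eps_n \to 0$, for $t_1=n$ and $c=1/n$. By (P3), we may assume that $D_n$ converges to a piece $O$ of an unstable leaf that does not meet the surfaces. By (d), there are a point $y$ in the inner half of $O$ and a time $t$ such that $\phi_ty$ is as close to $\cM_k$ as we wish. Since $\cM_k$ is invariant, $t$ is then large.

For large $n$, the set $F_tD_n$ thus contains a full disc that lies in $U^k_{r_*}$. The density of $(F_t)_*\nu_{D_n}$ on it is bounded below independently of $n$. Up to time $t$, the trajectories from $D_n$ stay at a fixed positive distance from the surfaces. Now (P4) gives a contradiction. \qed

\section{Pairs of discs near an invariant surface} \label{pairs}

Throughout this section, $\cM$ is one of the surfaces.

\subsection{The branching construction}

We first bring a part of a disc to a prescribed place.

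\begin{lemma} \label{steer}
There is $C$ such that, for $o \in \cM$, $t \geq C$ and a full disc $D \subset U_\delta$, one can find a non-random $t' \in [t,t+C]$ with the following property. If $\omega = Ce^{-t/C} + e^{Ct}(\delta+\eps_1)$ is small, then, for each admissible $F$, the set $F_{t'}D$ contains a full disc that is centered within $\omega$ of $o$ and lies within $\omega$ of the local unstable leaf of $o$.
\end{lemma}
\proof The projection of $D$ to $\cM$ is transversal to the weak stable foliation, whose leaves are uniformly dense in $\cM$. So, for some $t' \in [t,t+C]$, its inner half meets the stable leaf of $\phi_{-t'}o$ at a bounded leafwise distance from that point. Consider the part of the projection that $\phi_{t'}$ maps onto the ball of radius $2\rho$ about the image of the intersection point. At time $t'/2$, this part lies within $Ce^{-ct}$ of $\phi_{-t'/2}o$. By the local product structure, at time $t'$ it lies within $Ce^{-ct}$ of the local unstable leaf of $o$. Finally, $\dist(F_{t'}x,\phi_{t'}\bar{x}) \leq e^{Ct}(\delta+\eps_1)$ for $x \in D$. \qed
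\medskip

Near a point $o \in \cM$ we use flow-box coordinates $(a,s,b)$, in which $v = \partial/\partial s$, the $a$-plane is tangent to $E^u(o)$, and the $(s,b)$-plane is tangent to $E^{cs}(o)$. Given a small $r>0$, a \emph{plaque} is a piece of a nearly unstable submanifold that is a graph over $\{|a| \leq r\}$ and passes within $r$ of $o$. The \emph{gap} between two plaques is the difference $\Delta(a) = (\Delta s(a), \Delta b(a))$ of the two graphs. As $r \to 0$, the slopes of plaques tend to zero, and so does the angle between $E^{cs}$ and the $(s,b)$-plane near the plaques.

\begin{lemma} \label{branch}
Let $\mu$ be an ergodic measure on $\cM$, let $\eta>0$, and let $\mu(\Lambda)>0$. There is $o \in \Lambda$ such that, for each small $r$, there are arbitrarily large integers $T$ and finite sets $Y$ with
\[
Y \cup \phi_TY \subset \Lambda \cap \{x: \dist(x,o)<r\}, \qquad \#Y \geq e^{(h(\mu)-\eta)T},
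\]
for which the following holds if $\delta$ is small enough. Let $D,D' \subset U_\delta$ be plaques with gap at most $\delta$, and let $F$ be admissible. For each $y \in Y$, there are a time $T_y$ with $|T_y-T| \leq Cr$ and plaques $D_y \subset F_{T_y}D$, $D'_y \subset F_{T_y}D'$, whose gap is at most $C_T\delta$, such that:

(i) If $x$ is in the preimage of $D_y$ or $D'_y$, then $|a(x)| \leq r/2$ and $\dist(\phi_t\bar{x},\phi_ty) \leq Cr$ for $0 \leq t \leq T$.

(ii) The preimages of the plaques $D_y$, $y \in Y$, are disjoint, and on them the Jacobian of $F_{T_y}$ along $D$ is at most $e^{(\chi(\mu)+\eta)T}$. The same is true for $D'$.

The constant $C$ does not depend on $r$ or $T$.
\end{lemma}
\proof Let $B_T(y,r_0)$ be the ball of radius $r_0$ in the metric $\max_{t \leq T}\dist(\phi_tx,\phi_ty)$. By the Brin--Katok theorem \cite{BK}, for $\mu$-almost all $y$,
\[
\lim_{r_0 \downarrow 0}\liminf_{T \to \infty}\big(-T^{-1}\ln\mu(B_T(y,r_0))\big) = h(\mu).
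\]
Together with the ergodic theorem, this allows us to shrink $\Lambda$ so that, for some $r_0>0$, all $y \in \Lambda$ and all $T$ beyond a fixed threshold,
\[
\mu(B_T(y,r_0)) \leq e^{-(h(\mu)-\eta/2)T}, \qquad J_T(y) \leq e^{(\chi(\mu)+\eta/2)T}.
\]
Take $o \in \Lambda$ in the support of $\mu|_\Lambda$, and let $\Lambda'$ be the part of $\Lambda$ within $r/10$ of $o$. By Khintchine's recurrence theorem, $\mu(\Lambda' \cap \phi_{-T}\Lambda') \geq \mu(\Lambda')^2/2$ for infinitely many integers $T$. Let $Y$ be a maximal $(T,3Cr)$-separated subset of this intersection, with $C$ as in (i). If $3Cr \leq r_0$ and $T$ is large, $Y$ has the required cardinality.

Fix $y \in Y$. The local weak stable leaf of $y$ in $\cM$ meets the projection of $D$ at a point $\bar{x}$, where $x \in D$ and $|a(x)| \leq r/4$. Thus $\bar{x}$ is on the local stable leaf of $\phi_sy$ for some $|s| \leq Cr$. Put $T_y=T-s$. Then $\phi_{T_y}\bar{x}$ is within $Ce^{-cT}$ of $\phi_Ty$.

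Let $x' \in D'$ have the same coordinate $a$ as $x$. For small $\delta$ and $\eps$, the perturbed trajectories of $x$ and $x'$ are as close as we wish to that of $\bar{x}$ on $[0,T+1]$. At time $T_y$ they are therefore within $r/5$ of $o$. We take for $D_y$ and $D'_y$ the plaques through these two points. Property (i) follows from the backward contraction in (P1). Disjointness follows from (i) and the separation of $Y$. The bound on the Jacobian follows from (i) and the uniform continuity of $\ln J_1$, if $r$ is small. \qed
\medskip

We call the pairs $(D_y,D'_y)$ the \emph{children} of $(D,D')$. The construction can be repeated for each child, starting from its own time. We will use that, for fixed $T$ and for points $x_1,x_2$ within $C\delta$ of $\bar{x}$,
\begin{equation} \label{lin}
F_{T_y}x_2 - F_{T_y}x_1 = D\phi_{T_y}(\bar{x})(x_2-x_1) + o(|x_2-x_1|) \qquad \text{as}~~ \delta,\eps \to 0.
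\end{equation}

\subsection{Escape from the surface}

Let $\mu$ be ergodic with $\lambda=\lambda(\mu)>0$. Vectors in $E^{cs} \cap T\cM$ belong to the weak stable bundle of the Anosov flow and do not grow. Hence $\lambda$ is the top Lyapunov exponent of $D\phi_t|_{E^{cs}}$, and the corresponding Oseledets space $E^1$ satisfies $E^1 \cap T\cM = \{0\}$. Let $\mathcal{K}(\kappa)$ be the cone of non-zero vectors at an angle at most $\kappa$ from $E^1(o)$, in the coordinates near $o$.

\begin{lemma} \label{cone}
For each $\eta>0$, there is a set $\Lambda$ with $\mu(\Lambda)>0$ such that the following holds for $o \in \Lambda$, all small $\kappa$, all small $r$ (depending on $\kappa$), and all large integers $T$. Let $y$ and $\phi_Ty$ belong to $\Lambda$ and lie within $r$ of $o$. Let $x \in \cM$ satisfy $\dist(\phi_tx,\phi_ty) \leq r$ on $[0,T]$, and let $|T'-T| \leq r$. Then $D\phi_{T'}(x)$ maps $E^{cs}(x) \cap \mathcal{K}(2\kappa)$ into $\mathcal{K}(\kappa/2)$ and multiplies the lengths of these vectors by at least $e^{(\lambda-\eta)T}$.
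\end{lemma}
\proof Let $E^2$ be the sum of the other Oseledets spaces in $E^{cs}$. For each small $\eta'>0$, there are measurable Lyapunov norms $|\xi|_y = \max(|\xi^1|_y,|\xi^2|_y)$ on $E^1 \oplus E^2$ and a function $R$ (see \cite{BP}) such that
\[
|\xi|/2 \leq |\xi|_y \leq R(y)|\xi|, \qquad R(\phi_{\pm1}y) \leq e^{\eta'}R(y),
\]
and $D\phi_1$ multiplies these norms by at least $e^{\lambda-\eta'}$ on $E^1$ and by at most $e^{\lambda-4\eta'}$ on $E^2$. Let $\Lambda$ be a compact set of positive measure on which $R$ is bounded and the splitting is continuous.

By the local product structure, there is $|s| \leq Cr$ such that
\[
\dist(\phi_{j+s}x,\phi_jy) \leq Cre^{-c\min(j,T-j)}, \qquad 0 \leq j \leq T.
\]
Identify the spaces $E^{cs}$ at these pairs of points by projection. We have $R(\phi_jy) \leq Ce^{\eta'\min(j,T-j)}$. So, if $\eta'<c\vartheta$, the restrictions of $D\phi_1$ along the two trajectories differ by at most $Cr^\vartheta$ in the Lyapunov norms.

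Consider a vector with $|\xi^2|/|\xi^1| = \varsigma \leq 1$ in these norms. For small $r$, one step along the trajectory of $\phi_sx$ multiplies $|\xi^1|$ by at least $e^{\lambda-2\eta'}$ and makes the ratio at most $e^{-2\eta'}\varsigma + Cr^\vartheta \leq 1$. After $T$ steps, the ratio is at most $e^{-2\eta'T}+Cr^\vartheta$. For small $\kappa$ and $r$, vectors in $\mathcal{K}(3\kappa)$ have $\varsigma \leq 1$. The remaining factors $D\phi_s$ and $D\phi_{T'-T-s}$ are within $Cr$ of the identity. Taking $2\eta'<\eta$ completes the proof. \qed

\begin{lemma} \label{escape}
Let $\cM$ be attracting or repelling, with exponent $\gamma$. For each $\eta>0$, there is $\delta>0$ such that, for each full disc $D \subset U_\delta$ and each $k \leq \om$,
\[
\PP_{\nu_D}\big(\tau(V_k) \leq 2\ell^2\big) \geq \eps^{\gamma+\eta}.
\]
\end{lemma}
\proof Fix an ergodic $\mu$ with $\lambda = \lambda(\mu)>0$, and let $\eta \in (0,\lambda/2)$. By (\ref{gam}), it suffices to prove the bound with $(I(\mu)+2\eta)/(\lambda-2\eta)+o(1)$ in the exponent. Take $\Lambda$ from Lemma~\ref{cone} and $o$ from Lemma~\ref{branch}. Choose $\kappa$ so small that $\mathcal{K}(2\kappa)$ contains no vector tangent to $\cM$ at $o$. Then choose $r$, $T$ and $Y$ so that both lemmas apply, the first one with $Cr$ in place of $r$. Let $\delta_1 \ll r$ be a value of $\delta$ allowed in Lemma~\ref{branch}.

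\emph{Step 1: creating a gap.} By Lemma~\ref{steer}, if $\delta$ is small, there is a bounded non-random $t'$ such that $F_{t'}D$ contains a plaque $D_0$. Let $F'$ be the flow driven by $W+H$, where $H$ is non-random and $\dot{H}$ is supported on $[t'-1,t']$. Then $F_{s,t}=F'_{s,t}$ if $t \leq t'-1$ or $s \geq t'$. Expanding in $\eps$, we see that, with probability tending to one, both flows are admissible and, uniformly in $x$,
\[
F'_{t'-1,t'}x - F_{t'-1,t'}x = \eps G(x) + O(\eps^{3/2}),
\]
\[
G(x) = \int_0^1 D\phi_{1-s}(\phi_sx)\sum_i \dot{H}^i_{t'-1+s}\tilde{v}_i(\phi_sx) \, ds.
\]
By (e), we can choose $H$, with a norm independent of $r$, so that $G(\phi_{-1}o)$ is a unit vector in $E^1(o)$. Then $F'_{t'}D$ contains a plaque $D'_0$ whose gap from $D_0$ lies in $\mathcal{K}(\kappa)$ and has length at least $\eps/2$ at every point.

\emph{Step 2: growth of the gap.} The cone is transversal to $\cM$. So there is $\delta_2 \in (0,\delta_1]$ such that two plaques in $U_{\delta_2}$ whose gap lies in $\mathcal{K}(\kappa)$ have gap at most $\delta_1$. Call a pair \emph{terminal} if one of its plaques is not contained in $U_{\delta_2}$. Starting from $(D_0,D'_0)$, replace each non-terminal pair by its children.

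Let $x$ be in the preimage of the first plaque of a child. Take $x'$ on the second plaque of the parent such that $\xi=x'-x \in E^{cs}(\bar{x})$. The vector $\xi$ differs from the gap at $x$ by a relative error that is small with $r$. By (\ref{lin}), the new gap at $F_{T_y}x$ differs from $D\phi_{T_y}(\bar{x})\xi$ by such a relative error as well. By Lemma~\ref{cone}, the new gap is again in $\mathcal{K}(\kappa)$, and its length has been multiplied by at least $e^{(\lambda-2\eta)T}$. Consequently, every branch reaches a terminal pair in at most
\[
n = \lceil \ell/((\lambda-2\eta)T) \rceil
\]
generations. If $j(w)$ is the generation of a terminal pair $w$ and $N=\#Y$, then $\sum_w N^{-j(w)}=1$.

\emph{Step 3: counting.} Let $\mathcal{E}(W)$ be the $\nu_D$-measure of the points whose trajectories under the noise $W$ reach $V_k$ by time $2\ell^2$. One plaque of each terminal pair contains a disc of radius $\delta_2/4$ at distance at least $\delta_2/4$ from the surfaces. By Lemma~\ref{transit}, a subset of that plaque of volume at least $c$ reaches $V_k$ within time $\ell^2$. Pulling these subsets back, by $F$ or $F'$, and using Lemma~\ref{branch}(ii), we get
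\[
\mathcal{E}(W)+\mathcal{E}(W+H) \geq c\sum_w e^{-j(w)(\chi(\mu)+\eta)T} \geq ce^{-n(I(\mu)+2\eta)T} =: 2\epsilon_*.
\]
Hence one of the events $\{\mathcal{E}(W) \geq \epsilon_*\}$ and $\{\mathcal{E}(W+H) \geq \epsilon_*\}$ has probability at least $1/4$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, the first event has probability at least $c$ in either case. Thus $\EE\,\mathcal{E}(W) \geq c\epsilon_*$, as required. \qed

\begin{lemma} \label{hit}
Let $\mathcal{J} \subset \{1,\dots,\om\}$ be non-empty, and let $\gamma_{\mathcal{J}} = \max\{\gamma_j: j \leq m+1,~ j \notin \mathcal{J}\}$. For each $\eta>0$,
\[
\sup_{x \in M}\PP_x\Big(\tau\Big(\bigcup_{k \in \mathcal{J}}V_k\Big) > \eps^{-\gamma_{\mathcal{J}}-\eta}\Big) \to 0.
\]
\end{lemma}
\proof By Lemma~\ref{stand}, the distribution at time $\ell^2$ contains a mixture, of mass at least $c$, of measures $\nu_D$ on full discs. Take a small $\delta$. If $D \subset U^j_\delta$ with $j \in \mathcal{J}$, apply (P4). If $D \subset U^j_\delta$ with $j \notin \mathcal{J}$, apply Lemma~\ref{escape} with $k \in \mathcal{J}$. Otherwise $D$ contains a disc of radius $\delta/4$ to which Lemma~\ref{transit} applies. So, from any point, the set is reached by time $3\ell^2$ with probability at least $\eps^{\gamma_{\mathcal{J}}+\eta/2}$. The Markov property completes the proof. \qed

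\subsection{Loss of memory}

The following lemma says that a nearly harmonic function is nearly constant on a core.

\begin{lemma} \label{memory}
Let $\cM$ be attracting. Let $f=f^\eps: M \to [0,1]$ be continuous, and suppose that there is $c_0>0$ such that $|f(x)-\EE_xf(X^\eps_\tau)| \leq \eps^{c_0}$ for all $x \in V$ and all stopping times $\tau \leq \ell^3$. Then $\max_V f - \min_V f \to 0$.
\end{lemma}
\proof Fix $\eta_0>0$. Let $f^+$ and $f^-$ be the maximum and the minimum of $f$ on $V$, and put $K^\pm = \{x \in V: |f(x)-f^\pm| \geq \eta_0\}$. We will find points of $V \setminus K^+$ and $V \setminus K^-$ at which the values of $f$ differ by $o(1)$. Since $\eta_0$ is arbitrary, this will prove the lemma.

\emph{Step 1: two discs.} Start the process at a maximum point and stop it at $\tau(K^+) \wedge \ell^3$. By Lemma~\ref{stay}, $X^\eps_{\ell^3} \in V$ with probability at least $1-\eps^c$. The assumption on $f$ then gives $\eta_0\PP(\tau(K^+) \leq \ell^3) \leq \eps^c+\eps^{c_0}$.

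Apply Lemmas~\ref{stand} and~\ref{stay} at time $\ell^2$. We find a full disc $D^+$ for which both $\nu_{D^+}(M \setminus V)$ and the probability of reaching $K^+$ by time $2\ell^2$ from $\nu_{D^+}$ are bounded by a positive power of $\eps$. The first bound implies that all of $D^+$ is within a positive power of $\eps$ from $\cM$. Doing the same for a minimum point, we get $c_1>0$ and full discs with
\[
D^\pm \subset U_{\eps^{c_1}}, \qquad \PP_{\nu_{D^\pm}}\big(\tau(K^\pm) \leq 2\ell^2\big) \leq \eps^{c_1}.
\]

\emph{Step 2: choice of the branches.} Let $\bar{A}_t$ be the cocycle induced by $D\phi_t$ on $E^{cs}/\mathbb{R}v$ over $\cM$. Its exponents with respect to $\pi$ are the stable exponents of the Anosov flow and the normal exponents, so they are all negative. Choose $\lambda_0>0$ and an integer $n_0$ with $\int\ln\|\bar{A}_{n_0}\| \, d\pi < -4\lambda_0n_0$. Let $\Lambda$ be a set of positive $\pi$-measure on which the Birkhoff averages of $\ln\|\bar{A}_{n_0}\|$ under the ergodic map $\phi_{n_0}$ converge uniformly.

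Apply Lemma~\ref{branch} with $\mu=\pi$ and $\eta=\lambda_0c_1/20$. For small $r$ and large $T$, part (i) of that lemma and uniform continuity give
\begin{equation} \label{contr}
\|\bar{A}_{T_y}(\bar{x})\| \leq e^{-2\lambda_0T}
\end{equation}
for $x$ in the preimages of the children.

\emph{Step 3: two plaques.} Apply Lemma~\ref{steer} to $D^+$ and to $D^-$ with $t=c_2\ell$. Take $c_2$ so small that the factor $e^{Ct}$ in that lemma and the Jacobian of $F_{t'}$ along the discs are at most $\eps^{-c_1/3}$. The two times $t'$ may differ. By the Markov property at time $t'$ and Chebyshev's inequality, for each of the two discs we can select a realization of the noise up to that time which gives the following. There are $c_3>0$ and plaques $D,D' \subset U_{\eps^{c_3}}$, with gap at most $\eps^{c_3}$, such that
\[
\int_D \PP_x(\tau(K^+) \leq \ell^2) \, d\vol + \int_{D'} \PP_x(\tau(K^-) \leq \ell^2) \, d\vol \leq \eps^{c_1/2}.
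\]
Now fix one admissible $F$ for both plaques. Let $S^+ \subset D$ and $S^- \subset D'$ be the sets of points whose trajectories reach $K^+$ and $K^-$, respectively, by time $\ell^2$. We choose $F$ so that both sets have volume at most $\eps^{c_1/3}$.

\emph{Step 4: contraction of the gap.} Consider all descendants of $(D,D')$ up to generation $n=\lceil 2\ell/(\lambda_0T) \rceil$. For a pair, let $\zeta$ be the largest distance of its points from $\cM$, and let $\Delta_s=\max|\Delta s|$ and $\Delta_b=\max|\Delta b|$. We claim that the same quantities for a child satisfy
\begin{equation} \label{rec}
\begin{gathered}
\zeta' \leq e^{-\lambda_0T}\zeta + C_T\eps_1, \qquad \Delta_b' \leq e^{-\lambda_0T}\Delta_b + C_T\eps_1\Delta_s, \\
\Delta_s' \leq \Delta_s + C_T(\Delta_b+\eps_1\Delta_s).
\end{gathered}
\end{equation}
The first inequality follows from (\ref{contr}), since $A_t$ is a quotient of $\bar{A}_t$.

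For the other two, write $F$ for the map leading to the child, and let $x$ be in the preimage of its first plaque. Put $x_1=\phi_{\Delta s}x$, where the gap is taken at $x$. On the second plaque of the parent there is $x_2$ with $\xi=x_2-x_1 \in E^{cs}(\bar{x})$ and $|\xi| \leq C\Delta_b$. Since $DF \, v = v \circ F + O(\eps_1)$, we have $Fx_1 = \phi_{\Delta s}Fx + O(\eps_1\Delta_s)$. By (\ref{lin}) and (\ref{contr}), $Fx_2-Fx_1$ is the sum of a multiple of $\partial/\partial s$ of length at most $C_T\Delta_b$ and a vector of length at most $Ce^{-2\lambda_0T}\Delta_b$. Here $C$ does not depend on $T$. Moving $Fx_2$ along its plaque until its coordinate $a$ is that of $Fx$, we obtain (\ref{rec}).

By (\ref{rec}), all the pairs satisfy the assumptions of Lemma~\ref{branch}. In generation $n$, the plaques lie in $V$, and
\[
\Delta_s \leq C\eps^{c_3}, \qquad \Delta_b \leq \eps^2 + C\eps_1\eps^{c_3} = o(\eps).
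\]

\emph{Step 5: conclusion.} For a pair of generation $n$, add the volume of the image of $S^+$ in its first plaque and the volume of the image of $S^-$ in its second plaque. Recall that $h(\pi)=\chi(\pi)$. By Lemma~\ref{branch}(ii), the average of this sum over the $(\#Y)^n$ pairs is at most
\[
2e^{2\eta nT}\eps^{c_1/3} \leq C\eps^{c_1/3-c_1/5} \to 0.
\]
So some pair contains points $x^+$ and $x^-$, with the same coordinate $a$, that are outside these images. The elapsed time is less than $\ell^2$, and therefore $x^\pm \in V \setminus K^\pm$.

Interchanging the two points if necessary, we have $\dist(\phi_sx^+,x^-) = o(\eps)$ with $0 \leq s=o(1)$. Under $\PP_{x^+}$, the distance from $X^\eps_s$ to $x^-$ is then $o(\eps)$ in probability. By Lemma~\ref{small}(i) and the assumption on $f$,
\[
f(x^+) = \EE_{x^+}f(X^\eps_{s+1})+o(1) = \EE_{x^-}f(X^\eps_1)+o(1) = f(x^-)+o(1). \qed
\]

\section{Metastable distributions and the zero-noise limit} \label{meta}

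Let $Z_t$ be the index of the last core visited by time $t$. Let $p^\eps_k(x)$ be the probability that $V_k$ is the first core reached from $x$. For each $\eta>0$,
\begin{equation} \label{loc}
\sup_{x \in M}~\sup_{t \geq \eps^{-\eta}}\PP_x\big(X^\eps_t \notin V_1 \cup \dots \cup V_{\om}\big) \to 0.
\end{equation}
Indeed, by the Markov property, it suffices to take $t=\eps^{-\eta}$ with $\eta<\gamma_{\om}$. By Lemma~\ref{hit}, a core is reached by time $t/2$ with probability tending to one, and then Lemma~\ref{stay} applies.

\subsection{Transitions between attracting surfaces}

In this subsection $\om \geq 2$. Fix $k \leq \om$, and let $\sigma = \tau(\bigcup_{j \neq k}V_j)$.

\begin{lemma} \label{jump}
There is $c>0$ such that $\PP_x(Z_\sigma=j) \geq c$ for $x \in V_k$ and $j \leq \om$, $j \neq k$.
\end{lemma}
\proof Fix a small $\delta$. By Lemmas~\ref{stand} and~\ref{stay} and (P3), it suffices to start from $\nu_D$, where $D \subset U^k_{\delta/2}$ is a full disc. For an admissible $F$, let $S_n$ be the set of points $y$ in the inner half of $D$ for which $n$ is the first integer with $F_ny \notin U^k_\delta$. By Lemma~\ref{hit}, $\sum_{n \leq \eps^{-\gamma_k-1}}\nu_D(S_n) \geq c$ with probability at least $1/2$.

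Cover $F_nS_n$ by discs of radius $\delta/4$ as in Lemma~\ref{cover}. These discs are at distance at least $\delta/4$ from the surfaces. By (P1), their preimages lie in $D$ and stay in $U^k_{C\delta} \subset U^k_{\delta_*}$ up to time $n$. Lemma~\ref{transit} and (P2) give sets $G_n \subset D$, with $\nu_D(G_n) \geq c\nu_D(S_n)$, on which $Z_\sigma=j$.

A trajectory starting in $G_n$ is in $U^k_{\delta_*}$ up to time $n$ and in $U^j_{\delta_*}$ at time $n+t_1$. So each point belongs to at most $t_1+1$ of the sets $G_n$, and $\nu_D(\bigcup_n G_n) \geq c$. \qed
\medskip

Fix $x_k \in \cM_k$, and define $q_k=q_k(\eps)$ and $q_{kj}=q_{kj}(\eps)$ by
\[
\EE_{x_k}e^{-q_k\sigma} = \tfrac{1}{2}, \qquad q_{kj} = q_k\PP_{x_k}(Z_\sigma=j) ~~ (j \neq k), \qquad q_{kk}=-q_k.
\]

\begin{theorem} \label{expo}
We have $q_k = \eps^{\gamma_k+o(1)}$ and $cq_k \leq q_{kj} \leq q_k$ for $j \neq k$. Uniformly in $x \in V_k$ and $t \geq 0$,
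\[
\PP_x(q_k\sigma>t,~Z_\sigma=j) - e^{-t}\frac{q_{kj}}{q_k} \to 0, \qquad q_k\EE_x\sigma \to 1.
\]
\end{theorem}
\proof By Lemmas~\ref{stay} and~\ref{hit}, $\ln\sigma/\ell \to \gamma_k$ in probability, which gives the asymptotics of $q_k$. The bounds on $q_{kj}$ follow from Lemma~\ref{jump}.

For $a \geq 0$, the function $f(x) = \EE_x(e^{-aq_k\sigma}; Z_\sigma=j)$ is continuous. By the strong Markov property, for $x \in V_k$ and $\tau \leq \ell^3$,
\[
|f(x)-\EE_xf(X^\eps_\tau)| \leq \PP_x(\sigma \leq \ell^3) + aq_k\ell^3 \leq \eps^{c_0}.
\]
Thus Lemma~\ref{memory} applies. Every sequence $\eps \downarrow 0$ therefore has a subsequence along which $(q_k\sigma,Z_\sigma)$ converges in distribution, uniformly in $x \in V_k$, to a pair $(\xi,\zeta)$ whose law does not depend on $x$. A priori, $\xi \in [0,\infty]$.

Let $t>0$. By (\ref{loc}), on the event $\{q_k\sigma>t\}$ the process is in $V_k$ at time $t/q_k$, up to an event of vanishing probability. By the Markov property,
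\[
\PP(\xi>t+s,~\zeta=j) = \PP(\xi>t)\PP(\xi>s,~\zeta=j), \qquad s,t>0,
\]
first at continuity points and then, by right continuity, everywhere. Summing over $j$ gives $\PP(\xi>t)=e^{-at}$ with $a \in [0,\infty]$. Since $\EE e^{-\xi}=1/2$, we have $a=1$. Letting $s \downarrow 0$ shows that $\xi$ and $\zeta$ are independent.

Finally, this and Lemma~\ref{hit} imply that $\PP_x(q_k\sigma>2) \leq 1/2$ for all $x \in M$. So $q_k\sigma$ has uniformly exponential tails, and its mean converges as well. \qed

\subsection{The Markov chain approximation}

Let $Q^\eps=(q_{kj})$, with $Q^\eps=0$ if $\om=1$.

\begin{theorem} \label{chain}
For each $\eta>0$ and $j \leq \om$, uniformly in $x \in M$ and $t \geq \eps^{-\eta}$,
\[
\PP_x(X^\eps_t \in V_j) - \sum_{k=1}^{\om}p^\eps_k(x)\big(e^{tQ^\eps}\big)_{kj} \to 0.
\]
\end{theorem}
\proof If $\om=1$, this is (\ref{loc}). Let $\om \geq 2$. By (\ref{loc}), we can replace the event $\{X^\eps_t \in V_j\}$ by $\{Z_t=j\}$. It suffices to consider sequences $(\eps,x,t)$ along which
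\[
tq_k \to a_k \in [0,\infty], \qquad q_{ki}/q_k \to r_{ki}>0 ~~(i \neq k), \qquad p^\eps_k(x) \to p_k.
\]

By Lemma~\ref{hit}, the first core is reached in time $o(t)$ in probability. By Theorem~\ref{expo} and the strong Markov property, the successive values of $Z$ converge in distribution to a discrete chain $k_0,k_1,\dots$ with initial distribution $(p_k)$ and transition probabilities $r_{ki}$. Jointly with them, the holding times divided by $t$ converge to $\xi_n/a_{k_n}$, where the $\xi_n$ are independent standard exponential variables, independent of the chain. The same is true for the Markov chain generated by $Q^\eps$.

Suppose that some $a_k$ is finite. The discrete chain is irreducible, so the partial sums of $\xi_n/a_{k_n}$ almost surely exceed one after finitely many steps, and none of them equals one. The state at time $t$ is then an almost surely continuous function of these data, and both probabilities have the same limit.

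Now suppose that all $a_k$ are infinite, and let $q_i$ be the smallest of the rates. From any state, the chain is in state $i$ at time $1/q_i$ with probability at least $c$. Hence, at time $t_R=R/q_i$ and later, its distribution is within $Ce^{-cR}$ of the stationary one. For fixed $R$, the previous case shows that the same is true, up to $o(1)$, for the probabilities $\PP_y(X^\eps_{t_R} \in V_j)$, uniformly in $y \in M$. Apply the Markov property at time $t-t_R$ and let $R \to \infty$. \qed
\medskip

\noindent{\it Proof of Theorem~\ref{main}.} Part (i) is contained in Theorem~\ref{expo}. We have $u^\eps(t,x)=\EE_xg(X^\eps_t)$. By (\ref{loc}) and Lemma~\ref{equi}, uniformly in $x$ and $t \geq \eps^{-\eta}$,
\[
u^\eps(t,x) = \sum_{j=1}^{\om}\PP_x(X^\eps_t \in V_j)\int g \, d\pi_j + o(1).
\]
Part (iii) now follows from Theorem~\ref{chain}.

To prove (ii), fix a small $r>0$. Choose $t \geq 1$ so that $\phi_tx \in U^k_{r/2}$ for all $x \in \mathcal{B}_k$ outside a set of volume $r$. From such a point $x$, with probability tending to one, the process is in $U^k_r$ at time $t$ and has not visited any other core. Since the unstable foliation is absolutely continuous, the volume on $M$ is bounded by a finite mixture of measures $\nu_D$ on full discs. Apply Lemma~\ref{cover} at time $t$, and Lemma~\ref{moment} to the resulting discs over a time interval of length $\ell^2$. We obtain
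\[
\limsup_{\eps \downarrow 0}\int_{\mathcal{B}_k}(1-p^\eps_k) \, d\vol \leq r + Cr^\alpha,
\]
where $C$ does not depend on $r$ or $t$. It remains to let $r \downarrow 0$. \qed
\medskip

\noindent{\it Proof of Theorem~\ref{select}.} Let $p^{\eps,l}_k(x)$ be the probability that the chain with initial distribution $p^\eps(x)$ enters $\{1,\dots,l\}$ at the state $k$. Then $p^{\eps,l}_k \geq p^\eps_k$. If $\gamma_{l+1}<\theta<\gamma_l$, then, by Theorem~\ref{main}(i), with probability tending to one the chain enters this set before time $\eps^{-\theta}$ and makes no further jumps until that time. This proves (i).

Letting $t \to \infty$ in Theorem~\ref{main}(iii), we see that $\mu^\eps$ is asymptotically the mixture of the $\pi_k$ with the stationary weights of the chain. For $\om \geq 2$, these weights are comparable to $q_k^{-1}/\sum_jq_j^{-1}$, which proves (ii). Part (iii) follows from (ii), from (i) with $l=1$, and from the Markov property. \qed

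\subsection{Examples} \label{exam}

The following construction is a version of those in \cite{Kan} and \cite{DVY}. Let $v_{\mathcal{N}}$ generate the geodesic flow on the unit tangent bundle $\mathcal{N}$ of a closed surface of curvature $-1$. Let $\Theta$ be a closed connected manifold with marked points $\theta_1,\dots,\theta_m$, where either $\dim\Theta \geq 2$, or $\Theta$ is a circle and $m=2$. Put
\[
M = \mathcal{N}\times\Theta, \qquad \cM_k = \mathcal{N}\times\{\theta_k\}, \qquad v(y,\theta) = (v_{\mathcal{N}}(y), \varkappa w(y,\theta)),
\]
where $w(y,\theta_k)=0$ for all $y$ and $k$. For small $\varkappa>0$, assumptions (a) and (b) hold, and the unstable leaves have slope $O(\varkappa)$ over those of the geodesic flow.

Let $w_0$ be a field on $\Theta$ with a source at each $\theta_k$, and let $K$ be the complement of small open balls about these points. Each point of $K$ can be joined to $\theta_k$ by an arc that avoids the other marked points. So, for each $k$, there are finitely many fields that vanish at all marked points and have a sink at $\theta_k$, such that the basins of these sinks cover $K$. Assign a different closed geodesic to each of these fields, including $w_0$. Let $w(y,\cdot)$ coincide with each field when $y$ is in a small neighborhood of its geodesic. Elsewhere $w$ is arbitrary, and we can choose it so that all the surfaces are attracting. The geodesic assigned to $w_0$ gives measures with $\lambda(\mu)>0$, so (c) holds.

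To check (d), take a point of $O$ whose first coordinate is asymptotic to the geodesic assigned to $w_0$. At arbitrarily large times $t$, its second coordinate $\theta$ lies in $K$, and $\phi_tO$ contains the unit unstable ball about its image. Choose a field for which the basin of the sink $\theta_k$ contains a ball of a fixed radius about $\theta$. The unit unstable ball contains a point whose first coordinate enters the neighborhood of the corresponding geodesic in a bounded time and never leaves it. Meanwhile the second coordinate changes by $O(\varkappa)$, so this trajectory converges to $\cM_k$.

\medskip
\noindent{\bf Remark.} Suppose that $\varkappa \, \partial_\theta w(y,\theta_k) = \psi_k(y)\,\mathrm{Id}$, as is always the case when $\Theta$ is a circle. Since $\chi \equiv 1$, formula (\ref{gam}) says that $\gamma_k$ is the positive root of $\mathrm{Pr}(\gamma\psi_k)=1$, where $\mathrm{Pr}$ is the topological pressure of the geodesic flow. In general, $\gamma_k$ is the positive zero of the function $\mathcal{P}$ from Lemma~\ref{press}. This function takes the place of the principal eigenvalue in the non-linear spectral problem of \cite{FK2}.

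\end{document}
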